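\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\w{\mathcal W}
\def\B{\mathcal B}
\def\cc{\mathcal C}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\M{\mathcal M}
\def\pp{\mathcal P}
\def\Mod{\mathrm{Mod}}
\def\Fun{\mathrm{Fun}}
\def\Sh{\mathrm{Sh}}
\def\Loc{\mathrm{Loc}}
\def\Perf{\mathrm{Perf}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We construct, in every sufficiently large dimension, a Weinstein manifold with a Lagrangian cocore disk whose integral wrapped Floer cohomology is $\Z$. The attaching sphere of the corresponding handle has fully faithful Orlov functor, as it would if it had no Reeb chords. Thus the zero-or-infinite conjecture for wrapped Floer cohomology and the algebraic form of Arnold's chord conjecture fail over all coefficient rings at once.

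The main ingredient is a smooth dg category over $\Z$, built from a two-counter machine, whose inverse dualizing bimodule annihilates an exceptional object. As applications, we obtain objects of Rabinowitz Fukaya categories with endomorphisms of finite non-zero rank, and realize the integral cohomology ring of any finite connected complex as the wrapped Floer cohomology of a disk.
\end{abstract}

\title[The algebraic chord conjecture over the integers]{Counter machines and the failure of the algebraic chord conjecture over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

The purpose of this paper is to show that a Legendrian sphere in the boundary of a Weinstein domain need not have any Reeb chord visible to wrapped Floer cohomology, whichever coefficients are used.

Let $L$ be a connected non-compact exact Lagrangian, cylindrical at infinity, in a Liouville manifold $X$. The wrapped Floer cohomology $HW^*(L,L)$ of \cite{AS} comes from a complex generated by the cochains of $L$ and the Reeb chords of $\partial_\infty L$. A folk conjecture, recorded as Question 1 in \cite{Gan}, predicts that it is either zero or of infinite rank. A categorical version is a theorem of Ganatra \cite{Gan}: if $X$ is Weinstein of positive dimension, then the wrapped Fukaya category $\w(X)$ is zero or non-proper, and so is the object $L$. Ganatra, Gao and Venkatesh \cite{GGV} revisit this alternative as an application of their identification of the Rabinowitz Fukaya category with the formal punctured neighborhood of infinity of $\w(X)$.

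Much of the interest in the question comes from Arnold's conjecture \cite{Arn} that a closed Legendrian in a closed contact manifold has a Reeb chord. This has been proved in dimension three \cite{HT}, for boundaries of subcritical domains \cite{Moh}, and in many other cases, see e.g. \cite{Rit,BCS,She}. For a Legendrian $\Lambda$ in the boundary of a Weinstein domain $X$, wrapped Floer theory offers two tests. If $\Lambda=\partial_\infty L$ has no chord, then
\begin{equation}\label{eq:test1}
H^*(L)\to HW^*(L,L)
\end{equation}
is an isomorphism. Without assuming that $\Lambda$ bounds, if it has no chord then the Orlov functor
\begin{equation}\label{eq:test2}
\w(T^*\Lambda)\to\w(X,\Lambda)
\end{equation}
to the category stopped at $\Lambda$ is fully faithful (see \cite[Appendix B]{HSW}). By the \emph{algebraic chord conjecture} we mean the prediction that these tests always find a chord, for some choice of coefficients.

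The closest earlier work is that of Hu, Shende and Wang \cite{HSW}. They observe that full faithfulness of \eqref{eq:test2} forces the inverse dualizing bimodule of a smooth category to annihilate a non-zero object, and they give algebraic examples where this happens. Those examples are not realized there by symplectic manifolds. They also require a ground field which has characteristic zero or contains a unit of infinite order, and so do not exist over finite fields. This restriction matters, because a chord detected in any one characteristic exists. Our main result rules out all characteristics with a single example.

\begin{thm}[Theorems \ref{thm:disk} and \ref{thm:orlov} below]\label{thm:main}
For all sufficiently large $n$ there are an $(n-2)$-connected Weinstein domain $X'$ of dimension $2n$ and a Legendrian sphere $\Lambda\subset\partial X'$ with the following properties. Let $X$ be the result of attaching a handle to $X'$ along $\Lambda$, and let $D\subset X$ be the cocore of this handle.
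\begin{enumerate}[label=(\roman*)]
\item $HW^*(D,D;\Z)=\Z$. In particular \eqref{eq:test1} is an isomorphism for $L=D$.
\item The Orlov functor $\w(T^*\Lambda;\Z)\to\w(X',\Lambda;\Z)$ is fully faithful.
\end{enumerate}
\end{thm}

By base change, the same holds over every commutative ring. Local coefficients, which are what detect the chords of conormals in \cite{BCS}, add nothing here, since the relevant path spaces are simply connected. Through the surgery formulas of \cite{BEE,EL,AE}, which we do not use, the theorem says that the Chekanov--Eliashberg algebra of $\Lambda$ is quasi-isomorphic to its coefficient algebra, whether that is $\Z$ or $C_{-*}(\Omega\Lambda)$.

We do not claim that $\Lambda$ is free of chords for some contact form, only that its chords cancel. We also do not treat the closed-string analogue, and we make no attempt to minimize $n$.

The algebraic input is the following.

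\begin{thm}[Theorem \ref{thm:machine} and Lemma \ref{lem:poset} below]\label{thm:alg}
There is a smooth dg category $\B$ over $\Z$, the quotient of the perfect representations of a finite poset by finitely many objects, with a perfect module $M$ such that
\[
\End(M)=\Z\qquad\text{and}\qquad\B^!\otimes_\B M=0 .
\]
\end{thm}

Here is the idea of the proofs. Over a finite field, an automorphism has finite orbits on the representations of a given dimension, so some replacement is needed for a parameter of infinite order. We use a machine with two counters, in the sense of Minsky \cite{Min}, which enumerates $\mathbb N^2$. The counters are quiver representations, and $M$ is the direct sum of all the states through which the machine passes. The module $\B^!\otimes M$ is controlled by a direct limit of Ext groups along the run of the machine. These groups are large at every stage. However, each counter is repeatedly emptied and then rebuilt from nothing, and this destroys every unwanted class. Only the matrix entries $0$ and $1$ occur, so the argument is independent of the characteristic.

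To pass to geometry, we present $\B$-modules as sheaves on a ball with singular support along a hyperplane arrangement, double the ball, and attach handles along the doubled hyperplanes. The results of Ganatra--Pardon--Shende \cite{GPSd,GPSm} compute the wrapped Fukaya category of the result. The effect of the second half of the double on morphisms is measured by $\B^!$, so $M$ does not notice it. This step is an instance of the relation between wrapping once and the inverse dualizing bimodule found by Kuo and Li \cite{KL}. We prove the case we need directly.

\subsection{Rabinowitz Fukaya categories}
Rabinowitz wrapped Floer cohomology $RW^*$ vanishes on compact Lagrangians, and it is computed by a complex with a generator for each positive or negative chord. It can nevertheless be small without vanishing.

\begin{cor}\label{cor:rw}
For the disk of Theorem \ref{thm:main}, $RW^*(D,D;\Z)\cong H^*(S^{n-1};\Z)$ as graded groups.
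\end{cor}

\subsection{Prescribing wrapped Floer cohomology}
Tensoring with $\B$ removes the contribution of the inverse dualizing bimodule from any category with a suitable finite presentation. This leaves great freedom in the integral wrapped Floer cohomology of a disk.

\begin{thm}\label{thm:realize}
Let $K$ be a finite connected complex and $R$ a finitely presented ring. In all sufficiently large dimensions, each of the following holds for some cocore $D$ in some Weinstein manifold:
\begin{enumerate}[label=(\roman*)]
\item $HW^*(D,D;\Z)\cong H^*(K;\Z)$ as rings;
\item $HW^*(D,D;\Z)\cong H_{-*}(\Omega K;\Z)$ as rings;
\item $HW^0(D,D;\Z)\cong R$ as rings.
\end{enumerate}
\end{thm}

\subsection*{Overview of paper}
In \S\ref{sec:alg} we set up a class of finitely presented categories and a criterion for the vanishing of $\B^!\otimes M$. The counter machine is constructed and analyzed in \S\ref{sec:machine}. In \S\ref{sec:sheaves} we study sheaves on a doubled arrangement, and in \S\ref{sec:proof} we prove Theorem \ref{thm:main}. The applications are in \S\ref{sec:app}. Sections \ref{sec:machine} and \ref{sec:sheaves} are independent of each other.

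\section{Homological algebra of finite sketches}\label{sec:alg}

\subsection{Categorical preliminaries}\label{sec:prelim}
Write $\Mod$ for the derived $\infty$-category of abelian groups. All limits, colimits, tensor products and mapping complexes $\Hom$ are derived, and $\Ext^*$ is the cohomology of $\Hom$. For a finite simplicial set $K$, put $\Fun(K)=\Fun(K,\Mod)$. This is the category of modules over a dg category $\Z K$ with one cell for each non-degenerate simplex, so $\Z K$ is smooth. An object of $\Fun(K)$ is \emph{discrete} if its values lie in degree zero. Discrete objects are ordinary diagrams of abelian groups. We regard quivers as one-dimensional simplicial sets and identify posets with their nerves.

\begin{defn}
A \emph{finite sketch} $\mathsf K$ is a finite simplicial set $K$ with finitely many marked vertices, edges and squares. A \emph{model} is an object of $\Fun(K)$ sending marked vertices to zero, marked edges to isomorphisms, and marked squares to pushouts.
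\end{defn}

The category $\Mod(\mathsf K)$ of models is the right orthogonal of finitely many compact objects of $\Fun(K)$. It is therefore the module category of a smooth quotient of $\Z K$, and evaluation at any vertex is corepresented by a compact model. Sketches can be glued, and they have products, whose models are the diagrams that are models in each variable.

The following can be adjoined to a sketch without changing its category of models: a zero object, a composite of edges, a pushout or pullback, a finite direct sum of vertices with its inclusions and projections, and a map between such sums with prescribed matrix entries. Indeed, each is a finite amount of data whose space of choices is contractible by a universal property. We call this \emph{enlarging} the sketch.

\subsection{The inverse dualizing bimodule}
For modules $M,G$ over a dg category $A$, define
\begin{equation}
\Phi(M,G)=A\otimes_{A^e}\Hom_\Z(M,G),
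\end{equation}
the Hochschild chain complex with coefficients in the bimodule $\Hom_\Z(M,G)$. If $A$ is smooth, with inverse dualizing bimodule $A^!=\Hom_{A^e}(A,A^e)$, then
\begin{equation}\label{eq:shriek}
\Phi(M,G)=\Hom_{A^e}(A^!,\Hom_\Z(M,G))=\Hom_A(A^!\otimes_AM,G).
\end{equation}

\begin{lem}\label{lem:phi}
\begin{enumerate}[label=(\roman*)]
\item $\Phi$ is Morita invariant. If $A\to A'$ is a dg quotient, then $\Phi$ takes the same value on $A'$-modules whether it is computed over $A$ or over $A'$.
\item If $A=\Z K$, then $\Phi(M,G)$ has a finite filtration with graded pieces $\Hom_\Z(M(y),G(x))[d]$, one for each non-degenerate $d$-simplex, where $x$ and $y$ are its first and last vertices. In particular $\Phi$ takes colimits in $M$ to limits.
\item If $M$ has perfect values, then $\Phi(M,-)$ preserves colimits, and naturally
\[
\Hom_\Z(\Phi(M,G),T)=\Hom_A(G,M\otimes T)\qquad(T\in\Mod).
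\]
\end{enumerate}
\end{lem}
\begin{proof}
Hochschild homology with coefficients is Morita invariant, and a quotient satisfies $A'\otimes_AA'\simeq A'$. This gives (i). For (ii), use the cellular resolution of the diagonal bimodule. In (iii) we have $\Phi(M,G)=M^\vee\otimes_AG$, and the formula is the tensor-hom adjunction.
\end{proof}

We call a model $M$ of a sketch \emph{$!$-acyclic} if $\Phi(M,G)=0$ for every model $G$. By Lemma \ref{lem:phi}(i) and \eqref{eq:shriek}, this depends only on the category of models, and it says that the inverse dualizing bimodule of that category annihilates $M$.

\subsection{Reduction to posets}
A \emph{down-set} of a poset is a subset closed under passing to smaller elements. We write ${\downarrow}p=\{q:q\le p\}$.

\begin{lem}\label{lem:poset}
Let $x_0$ be a vertex of a finite sketch $\mathsf K$. There are a finite poset $\pp$, a minimal element $p_0$, and down-sets $S_1,\dots,S_r$ with an equivalence
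\begin{equation}\label{eq:C}
\Mod(\mathsf K)\simeq\cc:=\{G\in\Fun(\pp):\ \colim_{S_i}G=0\text{ for }1\le i\le r\}.
\end{equation}
It takes evaluation at $x_0$ to evaluation at $p_0$. Every value of an object of $\cc$ is zero or a value of the corresponding model.
\end{lem}
\begin{proof}
We first write each marking as a condition $\colim_{L}G=0$ for a map $L\to K$ with $L$ finite. For a marked vertex, $L$ is a point. A marked edge or square is a cone on a diagram $L_0$, which is a point or a span. Glue to $K$ a second cone on $L_0$ and mark its apex as zero. This does not change the models. The union $L$ of the two cones has the required property.

Let $L_1,\dots,L_s$ be the resulting diagrams. Replace $K$ by the mapping cylinder of $\{x_0\}\sqcup L_1\sqcup\dots\sqcup L_s\to K$, and require the edges $\{x\}\times\Delta^1$ of the cylinder to be invertible. Now $\{x_0\}$ and each $L_i$ is a subcomplex containing every simplex whose last vertex it contains.

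By \cite[Variant 6.3.7.17]{Ker} there is a map from a finite poset $\pp$ to $K$ which is universally localizing: every base change is a localization at the edges that become degenerate. Such a map is surjective and its base changes are cofinal. So the preimage of $L_i$ is a down-set $S_i$ with $\colim_{S_i}=\colim_{L_i}$. Take for $p_0$ a minimal element of the preimage of $x_0$. The models are now the $G\in\Fun(\pp)$ with $\colim_{S_i}G=0$ which invert finitely many specified relations $p<q$.

For each such relation adjoin a maximal element $z$, whose predecessors are ${\downarrow}p$. The colimit over ${\downarrow}z$ is $G(z)$. Requiring it to vanish means that $z$ carries no new data. The colimit over ${\downarrow}q\cup{\downarrow}z$ is then the cone of $G(p)\to G(q)$, and we require this to vanish too.
\end{proof}

\section{The counter machine}\label{sec:machine}

The goal of this section is the following.

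\begin{thm}\label{thm:machine}
There are a finite sketch $\mathsf B$, a vertex $x_0$, and a discrete $!$-acyclic model $M$ which corepresents evaluation at $x_0$ and has $M(x_0)=\Z$.
\end{thm}

Such an $M$ has $\End(M)=\Z$, so Theorem \ref{thm:alg} follows by Lemma \ref{lem:poset}.

\subsection{Counters}
A \emph{counter} is a representation in $\Mod$
\[
C=(W,V;\ \alpha\colon W\to V,\ \beta\colon V\to W,\ z\colon V\to V)
\]
of the evident quiver $Q$. A \emph{split counter} $Y$ consists of complexes $W_i,V_i$ and maps
\[
\alpha_i\colon W_i\to V_i,\qquad\beta_i\colon V_i\to W_i,\qquad z_{ij}\colon V_j\to V_i\qquad(i,j\in\{0,1\})
\]
such that $\alpha_1$, $\beta_1$ and $1-\beta_0\alpha_0$ are invertible. The last condition is equivalent to the invertibility of $1-\alpha_0\beta_0$, and to that of $\left(\begin{smallmatrix}1&\beta_0\\ \alpha_0&1\end{smallmatrix}\right)$. From $Y$ we extract two counters and a complex:
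\begin{align*}
\pi Y&=(W_0\oplus W_1,\ V_0\oplus V_1;\ \alpha_0\oplus\alpha_1,\ \beta_0\oplus\beta_1,\ (z_{ij})),\\
\delta Y&=(V_1,\ V_0;\ z_{01},\ z_{10},\ z_{00}),\\
\zeta Y&=W_0 .
\end{align*}
These forget the splitting, decrement, and test for zero, respectively.

In the other direction, for a complex $U$ let $O'U$ be the split counter with $W_0=U$ and all other terms zero. For a counter $C$, let $I'C$ be the split counter with
\begin{gather*}
W_0=0,\qquad W_1=V_1=W,\qquad V_0=V,\qquad\alpha_1=\beta_1=1,\\
z_{01}=\alpha,\qquad z_{10}=\beta,\qquad z_{00}=z,\qquad z_{11}=0 .
\end{gather*}
Put $O=\pi O'$ and $I=\pi I'$. By inspection
\begin{equation}\label{eq:rules}
\delta I'=\mathrm{id},\qquad\zeta I'=0,\qquad\delta O'=0,\qquad\zeta O'=\mathrm{id}.
\end{equation}
The number $a\ge0$ is represented by the counter $C_a=I^aO\Z$, which records the adjacency matrix of a path with $a+1$ vertices. It has the splitting $C'_a$ given by $C'_0=O'\Z$ and $C'_{a+1}=I'C_a$.

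On any counter let $c$ denote the operator $\beta\alpha$ on $W$ and $\alpha\beta$ on $V$. It commutes with $\alpha$ and $\beta$. Call a discrete split counter \emph{sharp} if $c=0$ on $W_0\oplus V_0$ and $c=1$ on $W_1\oplus V_1$. For any abelian group $T$, the split counter $C'_a\otimes T$ is sharp.

\begin{lem}\label{lem:etale}
If $Y$ and $Y'$ are split counters and one of them is sharp, then $\pi\colon\Hom(Y,Y')\to\Hom(\pi Y,\pi Y')$ is an isomorphism.
\end{lem}
\begin{proof}
Both sides are computed by the usual two-step complex for a quiver, with one term for each vertex and each arrow. The left side contains all four blocks of the arrow $z$, but only the diagonal blocks of $W$, $V$, $\alpha$ and $\beta$. The cone is therefore $\Hom(Y_0,Y'_1)\oplus\Hom(Y_1,Y'_0)$, where $Y_i=(W_i,V_i;\alpha_i,\beta_i)$ is a representation of the quiver with arrows $\alpha,\beta$ only.

In the path algebra of that quiver $c$ is central, so it acts in the same way on Ext groups through either argument. On each of the two summands, one of $c$ and $1-c$ acts by zero through the sharp argument and invertibly through the other. Both summands vanish.
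\end{proof}

\begin{lem}\label{lem:rigid}
Work in the ordinary categories of discrete objects.
\begin{enumerate}[label=(\roman*)]
\item The functor $(U,C)\mapsto OU\oplus IC$ is fully faithful.
\item If $Y$ is a split counter with $\pi Y=OU\oplus IC$, then $Y=O'U\oplus I'C$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $C=(W,V;\alpha,\beta,z)$. On $OU\oplus IC$ the operator $c$ is the projection onto the two copies of $W$, with kernel $U\oplus V$. A morphism commutes with $c$, so it preserves these four summands. It commutes with $\alpha_1=1$, so it acts in the same way on the two copies of $W$. Commuting with $(z_{ij})$ then says that it is a morphism of $C$. This proves (i).

In (ii), $c$ is idempotent and preserves the splitting of $Y$. It is invertible on $W_1\oplus V_1$, while $1-c$ is invertible on $W_0\oplus V_0$. So these two parts are its image and its kernel.
\end{proof}

\subsection{The machine and its run}
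A \emph{bicounter} is an object of $\Fun(Q\times Q)$. A \emph{split bicounter} is a split counter in the first variable and a counter in the second. Subscripts indicate the variable to which a functor is applied. For example $I_2^bO_2C=C\boxtimes C_b$. For a split bicounter $Z$, define the bicounter
\begin{equation}
FZ=I_2\delta_1Z\ \oplus\ O_2(I\zeta_1Z).
\end{equation}
In the second summand the counter $\zeta_1Z$ is incremented and moved to the first variable. By \eqref{eq:rules},
\[
F(C'_a\boxtimes C_b)=\begin{cases}C_{a-1}\boxtimes C_{b+1}&a\ge1,\\ C_{b+1}\boxtimes C_0&a=0.\end{cases}
\]
List the pairs $(a,b)$ in the order $(0,0),(1,0),(0,1),(2,0),(1,1),(0,2),\dots$. Let $P'_j=C'_a\boxtimes C_b$ for the $j$th pair, $j\ge0$, and let $P_j=\pi_1P'_j$. Then $FP'_j=P_{j+1}$.

A mapping complex of bicounters is a finite limit of mapping complexes in the first variable. Hence Lemma \ref{lem:etale} holds for $\pi_1$ whenever one argument is $P'_j\otimes T$.

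\begin{defn}
A \emph{lax run} is a triple $G=(U,Z,\theta)$ consisting of a complex $U$, a split bicounter $Z$, and a morphism
\[
\theta\colon\pi_1Z\to FZ\oplus(U\otimes P_0).
\]
It is a \emph{run} if $\theta$ is an isomorphism.
\end{defn}

The complex $\Hom(G,\bar G)$ between two lax runs is the fiber of
\begin{equation}\label{eq:hom}
\begin{split}
\Hom(U,\bar U)\oplus\Hom(Z,\bar Z)&\to\Hom\big(\pi_1Z,\ F\bar Z\oplus(\bar U\otimes P_0)\big),\\
(g,f)&\mapsto\bar\theta\circ\pi_1f-(Ff\oplus(g\otimes1))\circ\theta .
\end{split}
\end{equation}

Lax runs are the models of a finite sketch. To see this, enlarge the sketch of split counters to $\mathsf S'$, the quiver $Q$ to $\mathsf S$, and a point to $\mathsf O$, so that $\pi,\delta,I,O$ become restrictions along maps from $Q$. Pairs $(Z,U)$ are the models of $(\mathsf S'\times\mathsf S\times\mathsf O)\sqcup(\mathsf O\times\mathsf O)$. The bicounters $\pi_1Z$, $I_2\delta_1Z$, $O_2(I\zeta_1Z)$ and $U\otimes P_0$ are restrictions along four maps from $Q\times Q$. Along these maps, glue in the product of $Q\times Q$ with the sketch for a morphism from one object to a direct sum of three others.

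Marking the components of $\theta$ gives a sketch $\mathsf B$, on the same simplicial set, whose models are the runs. Let $x_0$ be the vertex with value $U$. The only marked squares describe direct sums, so the cohomological truncations of a run are runs.

Define the discrete run
\[
M=\Big(\Z,\ \bigoplus_{j\ge0}P'_j,\ \theta\Big),\qquad\theta\colon\bigoplus_{j\ge0}P_j=\bigoplus_{j\ge0}FP'_j\oplus P_0 .
\]
Its values are free abelian groups. It is the union of the lax runs $M_m=(\Z,\bigoplus_{j\le m}P'_j,\theta)$, whose values are free of finite rank.

\begin{prop}\label{prop:corep}
For every run $G=(U,Z,\theta)$, evaluation at $x_0$ is an isomorphism $\Hom(M,G)\to U$.
\end{prop}
\begin{proof}
Identify the target of \eqref{eq:hom} with $\prod_j\Hom(P_j,\pi_1Z)$ using $\theta$. The restriction of \eqref{eq:hom} to $\prod_j\Hom(P'_j,Z)$ is
\[
(f_j)\mapsto(\pi_1f_j-Ff_{j-1}),
\]
with $f_{-1}=0$. It is triangular for the complete filtration by $j$. Its diagonal terms are isomorphisms by Lemma \ref{lem:etale}. It is therefore an isomorphism, and the fiber of \eqref{eq:hom} is $\Hom(\Z,U)$.
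\end{proof}

\subsection{Discrete runs}
Fix a discrete run $G=(U,Z,\theta)$. We use $\theta$ to identify $\pi_1Z$ with $FZ\oplus(U\otimes P_0)$, and write $\mathrm{pr}\colon\pi_1Z\to FZ$ for the projection. Thus
\begin{equation}\label{eq:run}
\pi_1Z=O_2(OU\oplus I\zeta_1Z)\ \oplus\ I_2\delta_1Z .
\end{equation}

\begin{lem}\label{lem:structure}
There are split counters $Y^b$ and compatible decompositions
\begin{equation}\label{eq:decomp}
Z=\bigoplus_{b<r}Y^b\boxtimes C_b\ \oplus\ I_2^rZ^r\qquad(r\ge0)
\end{equation}
under which \eqref{eq:run} reads $\pi Y^0=OU\oplus I\zeta_1Z$ and $\pi Y^{b+1}=\delta Y^b$.

Moreover $Y^b$ has a direct summand $U\otimes C'_a$ for each $a\geq 0$, and $\zeta Y^b$ is the summand $U$ with $a=0$. The resulting projections $q_j\colon Z\to U\otimes P'_j$ satisfy $\pi_1q_{j+1}=F(q_j)\circ\mathrm{pr}$, and $\pi_1q_0$ is the given projection to $U\otimes P_0$.
\end{lem}
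\begin{proof}
The splitting of $Z$ is a pair of idempotent endomorphisms, one on each of the two counters in the second variable obtained by evaluating the first variable at a vertex of $Q$. By Lemma \ref{lem:rigid}(i), these idempotents respect \eqref{eq:run} and descend through $O_2$ and $I_2$. So do the invertibility conditions. Hence $Z=O_2Y^0\oplus I_2Z^1$, where $\pi Y^0=OU\oplus I\zeta_1Z$ and
\[
\pi_1Z^1=\delta_1Z=O_2\delta Y^0\oplus I_2\delta_1Z^1 .
\]
This has the same shape as \eqref{eq:run}. Repeating the argument gives \eqref{eq:decomp}.

Put $U_b=\zeta Y^b$ and $U_{-1}=U$. Applying $\zeta_1$ to \eqref{eq:decomp} and substituting into the formula for $\pi Y^0$ gives
\[
\pi Y^0=\bigoplus_{a=0}^{r}U_{a-1}\otimes C_a\ \oplus\ I^{r+1}C,\qquad C=\zeta_1Z^r .
\]
By Lemma \ref{lem:rigid}(ii), \eqref{eq:rules} and induction on $b\le r$,
\[
Y^b=\bigoplus_{a=0}^{r-b}U_{a+b-1}\otimes C'_a\ \oplus\ I'I^{r-b}C .
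\]
Applying $\zeta$ gives $U_b=U_{b-1}$. Since $r$ is arbitrary, every $U_b$ is identified with $U$. Each summand $U\otimes P_{j+1}$ of $\pi_1Z$ was obtained by applying $F$ to the summand $U\otimes P'_j$ of $Z$, which is the last assertion.
\end{proof}

Let $T=\Q/\Z$ and $U^*=\Hom(U,T)$, which is an ordinary abelian group since $T$ is injective. Put
\[
H_j=\Ext^*(\pi_1Z,\,P_j\otimes T).
\]
By Lemma \ref{lem:etale}, each $f\in H_j$ lifts uniquely to $f'\in\Ext^*(Z,P'_j\otimes T)$. Define
\begin{align*}
\Theta\colon H_j&\to H_{j+1},&\Theta f&=F(f')\circ\mathrm{pr},\\
\iota_j\colon U^*&\to H_j,&\iota_j\xi&=(\xi\otimes1)\circ\pi_1q_j .
\end{align*}
By Lemma \ref{lem:structure}, $\iota_j$ is injective and $\Theta\iota_j=\iota_{j+1}$. The next lemma says that once each counter has been emptied, nothing else survives.

\begin{lem}\label{lem:flush}
For each $j$ there is $k$ with $\Theta^k(H_j)\subset\iota_{j+k}(U^*)$.
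\end{lem}
\begin{proof}
Suppose $P_i=C_a\boxtimes C_b$. Call $f\in H_i$ \emph{synchronized} if it is the projection $\pi_1Z\to\pi Y^b\boxtimes C_b$ followed by $g\boxtimes\mathrm{id}$, for some $g\in\Ext^*(\pi Y^b,C_a\otimes T)$. In that case let $g'$ be the lift of $g$ given by Lemma \ref{lem:etale}. By uniqueness, $f'$ is the projection to $Y^b\boxtimes C_b$ followed by $g'\boxtimes\mathrm{id}$. We make three observations.
\begin{enumerate}[label=(\alph*)]
\item If $a=0$ and $f$ is arbitrary, then $\Theta f$ is synchronized. Indeed $\delta C'_0=0$, so the only non-zero component of $F(f')$ is $(I\zeta_1f')\boxtimes\mathrm{id}_{C_0}$. It is defined on a summand of $\pi Y^0\boxtimes C_0$.
\item If $a\ge1$ and $f$ is synchronized, so is $\Theta f$. Indeed $\zeta C'_a=0$, so $\Theta f$ is the projection to $\delta Y^b\boxtimes C_{b+1}=\pi Y^{b+1}\boxtimes C_{b+1}$ followed by $\delta g'\boxtimes\mathrm{id}$.
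\item If $a=0$ and $f$ is synchronized, then $\Theta f$ is the projection to $\zeta Y^b\otimes C_{b+1}\boxtimes C_0$ followed by $\zeta g'\otimes\mathrm{id}$. Here $\zeta g'\in\Ext^*(\zeta Y^b,T)=U^*$, so $\Theta f=\iota_{i+1}(\zeta g')$.
\end{enumerate}
Starting at $j$, apply $\Theta$ until $a=0$. Then apply (a), then (b) until $a=0$ again, and finally (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:machine}]
By Proposition \ref{prop:corep}, it remains to show that $\Phi(M,G)=0$ for every run $G$. The values of $M$ are free, so Lemma \ref{lem:phi}(ii) shows that $\Phi(M,-)$ has finite cohomological amplitude. As truncations of runs are runs, we may assume that $G$ is discrete.

We compute $\Ext^*(G,M_m\otimes T)$ using \eqref{eq:hom}. On cohomology, that map becomes
\begin{align*}
U^*\oplus\bigoplus_{j\le m}H_j&\to\bigoplus_{j\le m+1}H_j,\\
(\xi,f_0,\dots,f_m)&\mapsto(f_0-\iota_0\xi,\ f_1-\Theta f_0,\ \dots,\ f_m-\Theta f_{m-1},\ -\Theta f_m).
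\end{align*}
It is injective because $\iota_{m+1}$ is. Its cokernel is identified with $H_{m+1}/\iota_{m+1}U^*$ by $(h_j)\mapsto\sum_j\Theta^{m+1-j}h_j$. Hence
\[
\Ext^{*+1}(G,M_m\otimes T)=H_{m+1}/\iota_{m+1}U^*,
\]
and the inclusion $M_m\to M_{m+1}$ induces $\Theta$. By Lemma \ref{lem:flush}, each of these groups maps to zero in a later one.

By Lemma \ref{lem:phi}(iii), they are the Pontryagin duals of the cohomology groups of $\Phi(M_m,G)$. So for each $m$ there is $m'>m$ such that $\Phi(M_{m'},G)\to\Phi(M_m,G)$ vanishes on cohomology. The Milnor sequence now gives
\[
\Phi(M,G)=\lim_m\Phi(M_m,G)=0 .\qedhere
\]
\end{proof}

\section{Sheaves on a doubled arrangement}\label{sec:sheaves}

We use the microlocal sheaf theory of \cite{KS}, with unbounded complexes as in \cite{GPSm}. For a Legendrian $\Lambda$ at infinity in a cotangent bundle, $\Sh_\Lambda$ denotes the sheaves whose singular support at infinity lies in $\Lambda$. Throughout this section $\pp$ is a non-empty finite poset.

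\subsection{Geometric preliminaries}
Choose $n\ge4$ such that $\pp$ has at most $n+1$ down-sets. Label the vertices of the simplex $\Delta^n$ by down-sets, using each at least once. For $p\in\pp$, let $\ell_p$ be the affine function equal to $1$ at the vertices whose label contains $p$ and to $-1$ at the others. For each down-set $S$, choose an interior point $v_S$ near a vertex labeled $S$, so that $\ell_p(v_S)$ is positive for $p\in S$ and negative otherwise.

In barycentric coordinates put $\psi=\kappa+\sum_i\log t_i$, a strictly concave function on the open simplex. Take the constant $\kappa$ so large that the convex set $\Omega=\{\psi>0\}$ contains all the $v_S$. Take it also generic, so that $0$ is a regular value of $\psi$ on every intersection of the hyperplanes $\{\ell_p=0\}$. The \emph{double} of $\Omega$ is the real analytic sphere
\[
N=\{(v,y):y^2=\psi(v)\}\cong S^n .
\]
Both hemispheres $N_\pm=\{\pm y>0\}$ are identified with $\Omega$. We write $v_S^\pm\in N_\pm$ for the points over $v_S$.

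Let $\tilde U_p=\{\ell_p>0\}\subset N$ and $U_p=\{\ell_p>0\}\subset\Omega$. The wall $\partial\tilde U_p$ is a sphere $S^{n-1}$, meeting each hemisphere in an open ball. Let $\Lambda_p\subset S^*N$ be its outward conormal, which we identify with the wall. The projection from $N$ to the simplex is transverse to all intersections of the hyperplanes. Since no $\ell_p$ is a positive multiple of another, it follows that the Legendrian spheres $\Lambda_p$ are disjoint. Put $\Lambda_\pp=\bigsqcup_p\Lambda_p$.

By the choice of $\kappa$, there is a vector field near the equator which is tangent to all the walls and has $dy=1$. Thus the walls are products in a collar $\{|y|<\epsilon\}$.

Microlocalization along $\Lambda_p$ is the functor
\[
m_p\colon\Sh_{\Lambda_\pp}(N)\to\Loc(\Lambda_p),\qquad m_p\G=\mu hom(\Z_{\tilde U_p},\G)|_{\Lambda_p}.
\]
It identifies microsheaves on $\Lambda_p$ with local systems, and it preserves limits and colimits. Its stalk is the microstalk $\mu_p$.

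\subsection{Sheaves on a hemisphere}
Let $h_p\in\Fun(\pp)$ be the functor corepresented by $p$. If $p\le q$, then $\ell_p\ge\ell_q$, so $U_q\subset U_p$. Hence $h_p\mapsto\Z_{U_p}$ extends to a colimit-preserving functor from $\Fun(\pp)$ to sheaves on $\Omega$.

\begin{lem}\label{lem:hemisphere}
This functor is an equivalence from $\Fun(\pp)$ to the category of sheaves in $\Sh_{\Lambda_\pp}(\Omega)$ with zero stalk at $v_\varnothing$. The stalk of $G$ at $v_S$ is $\colim_SG$. If $p$ is minimal, then $\mu_pG=G(p)$.
\end{lem}
\begin{proof}
We have $\Hom(\Z_{U_q},\Z_{U_p})=C^*(U_q,U_q\setminus U_p)$. This is $\Z$ if $p\le q$. Otherwise $U_q\setminus U_p$ is convex and contains $v_{{\downarrow}q}$, and the complex is acyclic. So it agrees with $\Hom(h_q,h_p)$. Our sheaves are constant on the finitely many faces of the arrangement. Therefore $\Gamma(U_p,-)$ is a finite limit of stalks and $\Z_{U_p}$ is compact. This proves full faithfulness.

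For generation, let $\G\ne0$ be in the target. It is not locally constant, so the set $\mathcal T=\{q:\mu_q\G\ne0\}$ is non-empty, and the singular support of $\G$ at infinity is the union of the $\Lambda_q$ with $q\in\mathcal T$. Let $p$ be minimal in $\mathcal T$. We show that $\Gamma(U_p,\G)\neq0$.

Consider a smooth increasing family of convex bodies $B\subset\Omega$ with positively curved boundary. Any two such bodies, one inside the interior of the other, are joined by such a family, by interpolating their support functions. The outward conormal of $B$ meets $\Lambda_q$ exactly when $\min_B\ell_q=0$, and the tangency is then non-degenerate. By the microlocal Morse lemma \cite[5.4.17, 7.5.3]{KS}, sections of $\G$ over the interior of $B$ change only when this happens for some $q\in\mathcal T$. The change is a shift of $\mu_q\G$.

A small ball around $v_\varnothing$ can be expanded to exhaust $\Omega$ with no such event, so $\Gamma(\Omega,\G)=0$. Now take a small ball around $v_{{\downarrow}p}$. For $q\in\mathcal T\setminus\{p\}$ we have $\ell_q(v_{{\downarrow}p})<0$, by minimality of $p$. Thus this ball can be expanded to exhaust $U_p$ with no event, and to exhaust $\Omega$ with exactly one, for $q=p$. Hence $\Gamma(U_p,\G)$ is a shift of $\mu_p\G\ne0$.

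The last two statements compare colimit-preserving functors which agree on the diagram of the $h_q$.
\end{proof}

For $\G\in\Sh_{\Lambda_\pp}(N)$ with zero stalks at $v_\varnothing^\pm$, let $\G_\pm\in\Fun(\pp)$ be its restrictions to $N_\pm$. Conversely, $h_p\mapsto\Z_{\tilde U_p}$ defines a colimit-preserving functor $G\mapsto\tilde G$ to $\Sh_{\Lambda_\pp}(N)$, with $\tilde G_\pm=G$. Now $m_p\tilde h_q$ is zero for $q\ne p$ and is the constant local system $\underline\Z$ for $q=p$. So there is a natural isomorphism
\begin{equation}\label{eq:constant}
m_p\tilde G\simeq\underline{\mu_pG}.
\end{equation}

\subsection{The contribution of the lower hemisphere}

\begin{prop}\label{prop:square}
Let $\F,\G\in\Sh_{\Lambda_\pp}(N)$ have zero stalks at $v^\pm_\varnothing$. The total fiber of the square of restriction and microlocalization maps
\begin{equation}\label{eq:square}
\begin{array}{ccc}
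\Hom(\F,\G)&\longrightarrow&\prod_p\Hom(m_p\F,m_p\G)\\
\downarrow&&\downarrow\\
\Hom(\F_+,\G_+)&\longrightarrow&\prod_p\Hom(\mu_p\F_+,\mu_p\G_+)
\end{array}
\end{equation}
is $\Phi(\F_-,\G_-)[-n]$.
\end{prop}
\begin{proof}
Let $\mathcal J$ be the sheaf on $N$ given by the fiber of $\mathcal Hom(\F,\G)\to\prod_p\mathcal Hom(m_p\F,m_p\G)$. Since each wall meets $N_+$ in a ball, the total fiber is the fiber of $\Gamma(N,\mathcal J)\to\Gamma(N_+,\mathcal J)$. By excision, it depends only on the restrictions of $\F$ and $\G$ to $\{y<\epsilon\}$. The walls are products in the collar, so these restrictions are determined by $\F_-$ and $\G_-$. We may therefore assume that $\F=\tilde M$ and $\G=\tilde G$ for $M,G\in\Fun(\pp)$.

Both the total fiber and $\Phi(M,G)$ take colimits in $M$ to limits. For perfect $M$, both preserve colimits in $G$. So it suffices to give a natural isomorphism when $M$ and $G$ are perfect, in which case all the sheaves are constructible.

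Put $D'=\mathcal Hom(-,\Z)$. Sato's triangle \cite[4.3.1, 4.4.2]{KS} gives $\mathcal J=D'\tilde M\otimes\tilde G$. This sheaf is constant in the direction of the collar, so its sections over $N_+$ agree with those over the closure of $N_+$. The total fiber is thus $\Gamma_c(\Omega,D'M\otimes G)$. By Verdier duality and Lemma \ref{lem:phi}(iii),
\[
\Gamma_c(\Omega,D'M\otimes G)^\vee=\Hom(G,M)[n]=\Phi(M,G)^\vee[n].
\]
These complexes are perfect, so the claim follows by dualizing.
\end{proof}

\section{The Weinstein manifolds}\label{sec:proof}

\subsection{Wrapped Fukaya categories and sheaves}
We use the following results of Ganatra, Pardon and Shende, all over $\Z$.
\begin{enumerate}[label=(W\arabic*)]
\item\label{w1} For a closed analytic manifold $N$ and a closed analytic Legendrian submanifold $\Lambda\subset S^*N$, there is an equivalence $\Perf\,\w(T^*N,\Lambda)^{op}\simeq\Sh_\Lambda(N)^c$. It takes cotangent fibers off the front to corepresentatives of stalks. It takes the Orlov functor $\w(T^*\Lambda)\to\w(T^*N,\Lambda)$ to the left adjoint of microlocalization. See \cite[Theorems 1.1 and 1.4]{GPSm} and the compatibility stated after the latter.
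\item\label{w2} Let $Y^+$ be obtained from a Weinstein domain $Y$ by attaching a handle along a Legendrian sphere $\Sigma$, disjoint from a Legendrian stop $\mathfrak f$. Up to Morita equivalence, $\w(Y^+,\mathfrak f)$ is the homotopy pushout of
\[
\w(Y,\mathfrak f\cup\Sigma)\leftarrow\w(T^*\Sigma)\to\Z,
\]
where the cotangent fiber maps to the generator of $\Z$, which is the cocore \cite[Corollary 1.29]{GPSd}.
\item\label{w3} In the same situation, $\w(Y,\mathfrak f)$ is the quotient of $\w(Y^+,\mathfrak f)$ by the cocore. Indeed, by \ref{w2} this quotient is the quotient of $\w(Y,\mathfrak f\cup\Sigma)$ by the linking disk of $\Sigma$, and the stop removal theorem of \cite{GPSd} applies.
\end{enumerate}

\subsection{The construction}\label{sec:construction}
Let $\mathsf K$ be a finite sketch with a vertex $x_0$. Take $\pp$, $p_0$, $S_1,\dots,S_r$ and $\cc$ from Lemma \ref{lem:poset}, and put $S_0=\varnothing$. Form $N$ and the $\Lambda_p$ as in \S\ref{sec:sheaves}, for any sufficiently large $n$.

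Choose disjoint small balls in $N$, away from the walls, around the points $v^\pm_{S_i}$ for $0\le i\le r$. The cotangent bundles of these balls are critical handles of $T^*N$, with cotangent fibers as cocores. Let $X''$ be the Weinstein domain obtained by deleting them. The $\Lambda_p$ lie in $\partial X''$. Define
\[
X'=X''\cup\{\text{handles along }\Lambda_p,\ p\ne p_0\},\qquad\Lambda=\Lambda_{p_0},\qquad X=X'\cup\{\text{handle along }\Lambda\},
\]
and let $D$ be the cocore of the last handle. Since $X''$ has the homotopy type of a punctured $n$-sphere, $X'$ and $X$ are $(n-2)$-connected. In particular there is no ambiguity in gradings or orientation data.

Let $\M'$ be the category of sheaves $\G\in\Sh_{\Lambda_\pp}(N)$ with zero stalk at each $v^\pm_{S_i}$, equipped with complexes $E_p$ and isomorphisms $m_p\G\simeq\underline{E_p}$ for all $p\ne p_0$. Let $\M$ be defined in the same way, including $p=p_0$. By Lemma \ref{lem:hemisphere}, an object of either category has $\G_\pm\in\cc$. By \eqref{eq:constant}, $G\mapsto\tilde G$ lifts to a functor $\cc\to\M$.

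\begin{lem}\label{lem:modules}
There are equivalences
\[
\mathrm{Ind}\,\Perf\,\w(X',\Lambda)^{op}\simeq\M',\qquad\mathrm{Ind}\,\Perf\,\w(X)^{op}\simeq\M .
\]
The Orlov functor of $\Lambda$ corresponds to the left adjoint of $m_{p_0}\colon\M'\to\Loc(\Lambda)$. Up to shift, $D$ corepresents the functor $\G\mapsto\G_+(p_0)$ on $\M$.
\end{lem}
\begin{proof}
By \ref{w1} and \ref{w3}, the category associated to $(X'',\Lambda_\pp)$ consists of the sheaves in $\Sh_{\Lambda_\pp}(N)$ with the stated vanishing of stalks. On Ind-completions, the pushouts in \ref{w2} become pullbacks along right adjoints. The right adjoints on one side are the $m_p$. On the other side they are colimit-preserving functors $\Mod\to\Loc(\Lambda_p)$ taking $\Z$ to a local system whose stalk is a shift of $\Z$. Since $\Lambda_p$ is simply connected, such a functor is $E\mapsto\underline E$ up to shift. This gives the equivalences. The cocore $D$ corepresents $E_{p_0}=\mu_{p_0}\G$, which is $\G_+(p_0)$ by Lemma \ref{lem:hemisphere}.
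\end{proof}

\begin{lem}\label{lem:homs}
Suppose that $\F_-$ is $!$-acyclic in $\cc$. If $\F,\G\in\M$, then restriction is an isomorphism $\Hom_\M(\F,\G)\to\Hom(\F_+,\G_+)$. If $\F,\G\in\M'$, then
\[
\Hom_{\M'}(\F,\G)=\Hom(\F_+,\G_+)\times_{\Hom(\F_+(p_0),\,\G_+(p_0))}\Hom(m_{p_0}\F,m_{p_0}\G).
\]
\end{lem}
\begin{proof}
By Proposition \ref{prop:square}, the square \eqref{eq:square} is a pullback. Attaching the handle along $\Lambda_p$ changes the mapping complex by base change along
\[
\Hom(E_p^\F,E_p^\G)\to\Hom(m_p\F,m_p\G).
\]
The composite of this map with the map to $\Hom(\mu_p\F_+,\mu_p\G_+)$ is an isomorphism. So each attached handle removes the corresponding factor from the pullback.
\end{proof}

\subsection{Proof of the main theorem}
Let $M\in\cc$ be the object corepresenting evaluation at $p_0$.

\begin{thm}\label{thm:disk}
If $M$ is $!$-acyclic, then $CW^*(D,D)$ is quasi-isomorphic to $\End(M)^{op}$. In particular, the sketch $\mathsf B$ of Theorem \ref{thm:machine} gives Theorem \ref{thm:main}(i).
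\end{thm}
\begin{proof}
By Lemma \ref{lem:homs}, we have $\Hom_\M(\tilde M,\G)=\Hom(M,\G_+)=\G_+(p_0)$. So by Lemma \ref{lem:modules}, $\tilde M$ is the image of $D$, up to shift. Taking $\G=\tilde M$ shows that $\End(\tilde M)\to\End(M)$ is an isomorphism.
\end{proof}

\begin{thm}[Theorem \ref{thm:main}(ii)]\label{thm:orlov}
For the sketch $\mathsf B$, the Orlov functor $\w(T^*\Lambda)\to\w(X',\Lambda)$ is fully faithful.
\end{thm}
\begin{proof}
Write $m=m_{p_0}$. Call $\F\in\M'$ \emph{good} if both $\F_+$ and $\F_-$ have the form $E\otimes M$ with $E\in\Mod$. Since $M$ is compact with $\End(M)=\Z$, the functor $E\mapsto E\otimes M$ is fully faithful. So good objects are closed under shifts and cones.

If $\F$ is good, then $\F_-$ is $!$-acyclic by Lemma \ref{lem:phi}(ii). Also $\Hom(\F_+,\G_+)\to\Hom(\F_+(p_0),\G_+(p_0))$ is an isomorphism, because $M$ corepresents evaluation at $p_0$ and $M(p_0)=\Z$. Lemma \ref{lem:homs} therefore gives
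\begin{equation}\label{eq:good}
\Hom_{\M'}(\F,\G)\xrightarrow{\ \sim\ }\Hom(m\F,m\G)\qquad\text{for all }\G\in\M'.
\end{equation}
In particular $m$ is fully faithful on good objects. The object $\tilde M$ is good, with $m\tilde M=\underline\Z$.

Let $\mathcal L\in\Loc(\Lambda)$ corepresent the stalk at a point. It is a compact generator, with stalk $C_{-*}(\Omega S^{n-1})$. Each truncation $\mathcal L_i=\tau^{\ge-i}\mathcal L$ is a finite extension of shifts of $\underline\Z$. The tower $(\mathcal L_i)$ thus lifts along $m$ to a tower of good objects $\F_i$. Let $\F=\lim_i\F_i$, so that $m\F=\mathcal L$.

Restriction to a hemisphere preserves limits. Hence $\F_\pm=\lim_i(\tau^{\ge-i}E\otimes M)$, where $E$ is a stalk of $\mathcal L$. The values of $M$ lie in degree zero, so this tower stabilizes in each cohomological degree and its limit is $E\otimes M$. Thus $\F$ is good.

By \eqref{eq:good}, $\F$ is the image of $\mathcal L$ under the left adjoint of $m$, and the unit of the adjunction at $\mathcal L$ is an isomorphism. Since $\mathcal L$ generates, this left adjoint is fully faithful. We conclude by Lemma \ref{lem:modules}.
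\end{proof}

\section{Applications and examples}\label{sec:app}

\subsection{Rabinowitz Fukaya categories}
\begin{proof}[Proof of Corollary \ref{cor:rw}]
By definition \cite[\S4.2]{GGV}, $RW^*(D,D)$ is the cohomology of the cone of the continuation map
\[
\Hom_\Z(CW^{n-*}(D,D),\Z)\to CW^*(D,D).
\]
By Theorem \ref{thm:main}, the source has cohomology $\Z$ in degree $n$, and the target has cohomology $\Z$ in degree $0$. The map therefore vanishes on cohomology, and the cone has cohomology $\Z$ in each of the degrees $0$ and $n-1$.
\end{proof}

By \cite[Theorem 1.1]{GGV}, these groups are also the endomorphisms of the image of $D$ in the formal punctured neighborhood of infinity of $\w(X)$. They do not vanish, in agreement with the non-properness of $D$ proved in \cite{Gan}.

\subsection{Prescribing wrapped Floer cohomology}
Theorem \ref{thm:realize} follows from a more general statement.

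\begin{prop}\label{prop:universal}
Let $M_e$ corepresent a vertex $e$ of a finite sketch $\mathsf E$. For all sufficiently large $n$ there is a cocore $D$ in a Weinstein domain of dimension $2n$ with $CW^*(D,D)\simeq\End(M_e)^{op}$.
\end{prop}
\begin{proof}
Let $(\mathsf B,x_0,M)$ be as in Theorem \ref{thm:machine}. The model $M_e\boxtimes M$ of $\mathsf E\times\mathsf B$ corepresents the vertex $(e,x_0)$. Its endomorphism algebra is $\End(M_e)$, since $M(x_0)=\Z$. Hochschild chains of a tensor product can be computed one factor at a time, so
\[
\Phi(M_e\boxtimes M,G)=\Phi\big(M_e,\ x\mapsto\Phi(M,G(x,-))\big)=0
\]
for every model $G$. Now apply Theorem \ref{thm:disk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Triangulate $K$ and mark all its edges. The models are the local systems on $K$. A vertex is corepresented by a local system with endomorphism algebra $C_{-*}(\Omega K)$, which gives (ii).

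The limit over $K$ is built from the vertices by finitely many pullbacks and direct sums, so it becomes a vertex after enlarging the sketch. It is corepresented by the constant local system, whose endomorphism algebra is $C^*(K)$. This gives (i).

For (iii), take a quiver with one vertex and one loop for each generator of $R$. Write each relation as an equality between two sums of words. Enlarge the sketch so that both sides are edges, and attach a $2$-simplex identifying them. The models are the modules over the free dg algebra with these generators in degree $0$ and one generator in degree $-1$ for each relation. Its $H^0$ is $R$.
\end{proof}

\end{document}
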